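\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Sch}{\mathscr S}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\bL}{\mathbf L}
\newcommand{\bw}{\mathbf w}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
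\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nielsen-Olesen strings for every coupling]{Nielsen-Olesen strings for every value\\ of the coupling constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the abelian Higgs model in $\R^{1+n}$, $n\ge3$, whose vortex follows a given spatially compact timelike minimal submanifold of codimension two. The initial velocity is arbitrary, and every linearly stable equivariant vortex is allowed. In particular, the Nielsen-Olesen scenario holds for all values of the coupling constant. The solutions have complete asymptotic expansions in the vortex width $\e$. For a degree one string in $\R^{1+3}$, the zero set of the Higgs field lies within $O(\e^4)$ of the worldsheet. At critical coupling, the curvature of the worldsheet splits strings of higher degree.
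\end{abstract}

\maketitle

\section{Introduction}

Nielsen and Olesen \cite{NO} predicted that thin vortex lines in the abelian Higgs model move as Nambu-Goto strings. Czubak and Jerrard \cite{CJ} proved a form of this statement for strings in $\R^{1+3}$ that start from rest, with a cross-section that minimizes the two-dimensional energy. Their theorem applies to the degree one vortex of Nielsen and Olesen when the coupling constant $\lambda$ equals $1$ or is large. For other $\lambda$, this application depends on a conjecture of Jaffe and Taubes \cite{JT} that, to our knowledge, is still open.

Here we prove the prediction for every $\lambda>0$, without that conjecture. Linear stability of the vortex turns out to be enough. We also allow any initial velocity and any dimension, and we describe the solution pointwise, inside the core, to all orders.

The argument of \cite{CJ}, like that of \cite{J}, is based on nonlinear energy estimates, and this is why a global minimizer is needed. We instead linearize about a very accurate approximate solution. This scheme was developed by del Pino, Jerrard and Musso \cite{dPJM} for scalar wave equations and hypersurfaces starting from rest. Geevechi and Jerrard \cite{GJ} carried it out for the abelian Higgs model, for $\lambda=1+O(\e^2)$ and vortices clustered around a \emph{flat} worldsheet. They found that the cluster evolves by a wave map into the vortex moduli space, which extends work of Stuart \cite{St}. They also point out that the minimal surface law had been proved only for $n=3$.

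In Riemannian signature, solutions concentrating on minimal submanifolds are constructed in \cite{Br,BdP}. Li and Orriols \cite{LO} have recently found an effective functional for energy minimizers that concentrate with multiplicity. The action \eqref{redaction} below is its Lorentzian counterpart.

The statements require some preparation, to which we now turn.

\subsection{The abelian Higgs model}
A configuration $\cU=(\vp,\A)$ consists of a complex function and a real $1$-form on a subset of $\R^{1+n}$, $n\geq3$. The metric has signature $(-,+,\dots,+)$. We put $D_\mu=\p_\mu-i\A_\mu$, $\F=d\A$ and $\ip{f,g}=\operatorname{Re}(f\bar g)$. The Lagrangian is
\begin{equation}\label{lag}
\frac12\ip{D_\mu\vp,D^\mu\vp}+\frac{\e^2}4\F_{\mu\nu}\F^{\mu\nu}+\frac\lambda{8\e^2}(|\vp|^2-1)^2 .
\end{equation}
Its field equations are $\cE(\cU)=0$, where
\begin{equation}\label{ahm}
\cE(\cU):=\Big(-D^\nu D_\nu\vp+\frac{\lambda}{2\e^2}(|\vp|^2-1)\vp,\ \ -\e\,\p^\nu\F_{\nu\mu}-\frac1\e\ip{i\vp,D_\mu\vp}\Big).
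\end{equation}
The component $\mu=0$, written $\cE_0(\cU)=0$, is the Gauss constraint on Cauchy data. We measure energy by $e_\e(\cU):=|D\vp|^2+\e^2|\F|^2+\e^{-2}(|\vp|^2-1)^2$, using Euclidean norms.

\subsection{Vortices in 2 dimensions}
For $u=(\phi,\alpha)$ on $\R^2=\C$, with $D_j=\p_j-i\alpha_j$ and $F=d\alpha$, let
\[
e(u)=\frac12|D\phi|^2+\frac12F_{12}^2+\frac\lambda8(|\phi|^2-1)^2,\qquad E(u)=\int_{\R^2}e(u)\,dz .
\]
The equivariant vortex of degree $m\ge1$ is the critical point
\[
u^m=\big(f_m(r)e^{im\theta},\ m\,a_m(r)\,d\theta\big)
\]
obtained by minimizing $E$ among pairs of this form. Here $f_m>0$ for $r>0$, $f_m\sim cr^m$ at $0$ with $c>0$, and $1-f_m$, $1-a_m$ decay exponentially; see \cite{BC,GS}. By the profile equations their derivatives decay too. Negative degrees are obtained by conjugation.

Gustafson and Sigal \cite{GS} showed that $u^m$ is linearly unstable if $m\ge2$ and $\lambda>1$. We treat all the remaining cases, which we call nondegenerate and critical:
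\[
\text{(N)}\quad m=1\ \text{ or }\ \lambda<1;\qquad\qquad\text{(C)}\quad m\ge2\ \text{ and }\ \lambda=1 .
\]
In both cases $u^m$ belongs to a family of critical points $V(q)$, $q\in\cM$, with $V(0)=u^m$. The Higgs field of $V(q)$ has the same zeros as a polynomial $p_q$.
\begin{itemize}
\item In case (N), $\cM=\C$, $p_q=(z-q)^m$, and $V(q)$ is a translate of $u^m$.
\item In case (C), $\cM=\C^m$. For $q=(c_1,\dots,c_m)$ we set $p_q=z^m+c_1z^{m-1}+\dots+c_m$, and $V(q)$ is the solution of Taubes \cite{T}.
\end{itemize}
The gauge of $V(q)$ is fixed in Lemma \ref{L:family}. We give $\cM$ its $L^2$ metric $\mathfrak g$, see \eqref{Z}. Rotating the zeros by $e^{is}$ defines isometries $R_s$ of $\cM$, with generator $\cR$. The second moments of a vortex are
\[
M^{jk}(q):=\int_{\R^2}z^jz^k\,e(V(q))\,dz,\qquad I(q):=M^{11}(q)+M^{22}(q).
\]

\subsection{Timelike minimal surfaces and normal coordinates}\label{S:coords}
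Throughout, $T<\infty$, and $\Gamma\subset(-T,T)\times\R^n$ is a smooth, embedded, orientable, timelike submanifold of codimension $2$ with zero mean curvature. We assume that $t:\Gamma\to(-T,T)$ is proper. For $n=3$, $\Gamma$ is the worldsheet of finitely many closed strings.

Flowing orthogonally to the time slices identifies $\Gamma$ with $(-T,T)\times\Sigma$, where $\Sigma$ is the slice $t=0$. We use coordinates $y^a$ in which $y^0=t$ and the others are coordinates on $\Sigma$. The induced metric $\gamma$ then has $\gamma_{00}<0$ and $\gamma_{0a}=0$ for $a\ge1$.

Let $\bar\nu_1,\bar\nu_2$ be the orthonormal normal frame of Lemma \ref{L:frame}. The shape operators $K_j$ and the normal connection $\omega=\omega_ady^a$ are defined by
\[
\p_a\bar\nu_1=-K_1\p_a+\omega_a\bar\nu_2,\qquad \p_a\bar\nu_2=-K_2\p_a-\omega_a\bar\nu_1 .
\]
Minimality says that $\tr K_j=0$. Put $S_{jk}:=\tr(K_jK_k)$, $\Omega:=d\omega$, and
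\[
\psi(y,\xi):=y+\xi^j\bar\nu_j(y),\qquad\psi_\e(y,z):=\psi(y,\e z),\qquad\cN_r:=\psi(\Gamma\times B_r).
\]
Our results concern times $|t|\le T_0<T$. We therefore decrease $T$ slightly, and assume that all data on $\Gamma$ are smooth up to $|t|=T$ and that $\psi$ is an embedding for small $|\xi|$.

Let $z^\perp=(-z^2,z^1)$ and $\vartheta^j:=dz^j+(z^\perp)^j\omega$. Any configuration near $\Gamma$ can be written as
\begin{equation}\label{profile}
\psi_\e^*\vp=\phi,\qquad\psi_\e^*\A=\alpha_j\vartheta^j+(\beta_a-m\omega_a)\,dy^a .
\end{equation}
With $u=(\phi,\alpha)$, we call $(u,\beta)$ the \emph{profile} of $\cU$. It is a function of $(y,z)$. The Nielsen-Olesen configuration $\cU^{\rm NO}$ is the one with profile $(u^m,0)$.

\subsection{The reduced equation}
For $q:\Gamma\to\cM$ let $\nabla_aq:=\p_aq+\omega_a\cR q$, and consider the action
\begin{equation}\label{redaction}
\int_\Gamma\Big(\frac12\gamma^{ab}\mathfrak g(\nabla_aq,\nabla_bq)-W(y,q)\Big)\,d{\rm vol}_\gamma,\qquad W:=\frac12S_{jk}(y)M^{jk}(q).
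\end{equation}
Its Euler-Lagrange equation is the semilinear wave system
\begin{equation}\label{reduced}
\nabla^a\nabla_aq+\grad_{\mathfrak g}W=0 .
\end{equation}
Here $\nabla_a$ acts on a vector field $Q$ along $q$ by the metric connection $\nabla^{\mathfrak g}_aQ+\omega_a\nabla^{\mathfrak g}_Q\cR$. In case (N), \eqref{reduced} is the Jacobi equation $\nabla^a\nabla_aq+Sq=0$ of $\Gamma$; see Section \ref{S:2d}. In particular $q=0$ is then a solution.

\subsection{Main theorems}
All estimates are understood as $\e\to0$.

\begin{thm}\label{T1}
Assume {\rm(N)} or {\rm(C)}. Let $q$ be a smooth solution of \eqref{reduced} on $\Gamma$, and let $T_0<T$. Then there are $\delta>0$ and, for all small $\e$, smooth solutions $\cU_\e$ of $\cE(\cU_\e)=0$ on $[-T_0,T_0]\times\R^n$ with the following properties.
\begin{enumerate}
\item[(a)] There are smooth functions $u_k(y,z)$, $\beta_k(y,z)$, of Schwartz class in $z$, such that for all $N,l$ the profile of $\cU_\e$ satisfies
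\[
\Big\|u-V(q)-\sum_{k=1}^{N-1}\e^ku_k\Big\|_{C^l}+\Big\|\beta-\sum_{k=0}^{N-1}\e^k\beta_k\Big\|_{C^l}\le C_{N,l}\,\e^N
\]
on $\psi_\e^{-1}(\cN_\delta\cap\{|t|\le T_0\})$.
\item[(b)] Let $d=|\xi|$ in $\cN_\delta$ and $d=\delta$ elsewhere. For every $N$,
\[
\sup_{|t|\le T_0}\int_{\R^n}(1+d/\e)^N\,e_\e(\cU_\e)\,dx\le C_N .
\]
\item[(c)] For all integers $s>n/2$ and $N$ there is $N'$ with the following property. Suppose that smooth Cauchy data satisfy the Gauss constraint and differ from those of $\cU_\e$ by at most $\e^{N'}$ in $H^{s+1}\times H^s$. Then, after a gauge transformation, they launch a solution that stays within $\e^N$ of $\cU_\e$ in this norm for $|t|\le T_0$.
\end{enumerate}
\end{thm}

The Nielsen-Olesen scenario is the case $m=1$, $n=3$ of the next theorem.

\begin{thm}\label{T2}
Assume {\rm(N)} and take $q=0$. Let $\iota=2$ if $n=3$ and $\iota=1$ if $n\ge4$. The solutions in Theorem \ref{T1} can be chosen so that, for every $N$,
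\begin{equation}\label{pointwise}
|\vp_\e-\vp^{\rm NO}|+\e|\A_\e-\A^{\rm NO}|\le C_N\,\e^\iota(1+d/\e)^{-N}\quad\text{in }\cN_\delta\cap\{|t|\le T_0\}.
\end{equation}
If $m=1$, then in $\{|t|\le T_0\}$ the zero set of $\vp_\e$ coincides with a smooth normal graph $\{\psi(y,h_\e(y))\}$. In every $C^l$ norm, $h_\e=\e^2h+O(\e^3)$, where $h$ is the solution with zero Cauchy data of
\begin{equation}\label{correction}
(\nabla^a\nabla_ah+Sh)^j=-\frac{I(0)}{2E(u^1)}\,\tr(K_jK_kK_k).
\end{equation}
If moreover $n=3$, then $h_\e=O(\e^4)$ in every $C^l$ norm.
\end{thm}

In the critical case the cross-section does not stay equivariant.

\begin{thm}\label{T3}
Assume {\rm(C)} and $n=3$. For any smooth Cauchy data at $t=0$, equation \eqref{reduced} has a smooth solution on all of $\Gamma$, so Theorem \ref{T1} applies for every $T_0<T$.

The constant $q=0$ solves \eqref{reduced} on an open set if and only if $S$ is a multiple of the identity at each point of that set. If $\Gamma$ starts from rest and $q$ has zero Cauchy data, then there are points $y$, with $y^0>0$ arbitrarily small, at which $p_{q(y)}$ has at least two distinct roots.
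\end{thm}

By Theorem \ref{T1}(a) and a degree argument, the zeros of $\vp_\e$ in the normal disc at such a point spread over a distance comparable to $\e$.

\begin{rem}
The main theorem of \cite{CJ} bounds three spacetime integrals by $C\e^2$. They are the integral of $d^2e_\e$ near $\Gamma$, the integral of $e_\e$ away from $\Gamma$, and the integral of the square of the left side of \eqref{pointwise}. The last bound has the size of the core itself, so it does not identify the cross-section.

Theorem \ref{T1}(b) recovers the first bound and improves the second to $O(\e^N)$ for every $N$. For $n=3$, \eqref{pointwise} improves the third to $C\e^6$. Our $\A^{\rm NO}$ contains a term $m(a_m-1)\omega$ that is absent in \cite{CJ}; with their definition the bound is $C\e^4$. In case (C), Theorems \ref{T1} and \ref{T3} recover the third bound and show that, for these solutions, it cannot be improved.
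\end{rem}

\begin{rem}
Anderson, Bonjour, Gregory and Stewart \cite{ABGS} found, by formal expansion, that finite width first affects the motion of a string at fourth order. The last assertion of Theorem \ref{T2} confirms this. Remark \ref{R:sharp} shows that the $\e^4$ term need not vanish.
\end{rem}

\begin{rem}
We prove nothing when $m\ge2$ and $\lambda>1$, where the hypotheses of \cite{CJ} are conjectured to fail. We do not settle the Jaffe-Taubes conjecture. Also, where they apply, the stability estimates of \cite{CJ} allow much larger and rougher perturbations than Theorem \ref{T1}(c).
\end{rem}

\subsection{Some notation}
Greek indices refer to $\R^{1+n}$, the indices $a,b$ to $\Gamma$, and $j,k,l\in\{1,2\}$ to the normal plane. Repeated indices are summed. We write $\Box=\p^\mu\p_\mu$, $(\cdot,\cdot)$ for real $L^2$ inner products, and $\Sch$ for the Schwartz class on $\R^2$. A map into $\Sch$ is smooth if it is smooth into each space $\ip z^{-k}H^k$, where $\ip z=(1+|z|^2)^{1/2}$. Finally, $O(\e^\infty)$ means $O(\e^N)$ for every $N$.

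\subsection{Organization of this paper}
Section \ref{S:2d} collects the facts we need about vortices in the plane. In Section \ref{S:approx} we write the model in normal coordinates and solve it up to $O(\e^\infty)$. Section \ref{S:energy} contains the central estimate, a bound for the linearized equation that is uniform in $\e$. The theorems are proved in Section \ref{S:proofs}.

\section{Vortices and their linearization in 2 dimensions}\label{S:2d}

The material in this section is essentially known. For $u=(\phi,\alpha)$ and a variation $w=(\eta,b)$, put
\[
G_u\chi:=(i\chi\phi,d\chi),\qquad G_u^*w=\ip{i\phi,\eta}-\p_jb_j,\qquad Y_j(u):=(D_j\phi,F_{jk}dz^k).
\]
Thus $G_u^*G_u=-\Delta+|\phi|^2$. Let $E'$ and $E''$ denote the $L^2$ gradient and Hessian of $E$. The gauge-fixed Hessian $L_u:=E''(u)+G_uG_u^*$ is
\begin{equation}\label{L}
L_uw=\Big(-D_jD_j\eta+\Lambda_\phi\eta+2ib_jD_j\phi,\ \ -\Delta b_k+|\phi|^2b_k+2\ip{iD_k\phi,\eta}\Big),
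\end{equation}
where $\Lambda_\phi\eta:=\frac\lambda2(|\phi|^2-1)\eta+\lambda\ip{\phi,\eta}\phi+\ip{i\phi,\eta}i\phi$. At a critical point, $E''G=0$, $G^*E''=0$ and $G^*Y_j=0$.

Rotations act on pairs, and on variations, by
\[
R_s(\phi,\alpha):=\big(e^{ims}\phi(e^{-is}\,\cdot\,),\ (e^{-is})^*\alpha\big).
\]
This action fixes $u^m$. Its generator is $\cR u=(im\phi-\p_\theta\phi,-\mathcal L_{\p_\theta}\alpha)$, and Cartan's formula gives
\begin{equation}\label{Ru}
\cR u=-(z^\perp)^jY_j(u)+G_u(m-\alpha\cdot z^\perp).
\end{equation}

\begin{lem}\label{L:weights}
Let $A$ be the sum of $-\Delta$, a first order operator whose coefficients are bounded with all derivatives, and a finite rank operator with Schwartz integral kernel. If $A:H^2\to L^2$ is invertible, then so is $A:\ip z^{-k}H^{k+2}\to\ip z^{-k}H^k$ for every $k\ge0$.
\end{lem}

\begin{proof}
By elliptic regularity $A:H^{k+2}\to H^k$ is invertible. The conjugated operator $\ip{\kappa z}^kA\ip{\kappa z}^{-k}$ converges to $A$ in operator norm as $\kappa\to0$, so it is invertible for small $\kappa>0$.
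\end{proof}

By Poincar\'e's inequality, the lemma applies to $-\Delta+|\phi|^2$ for each of our vortices.

\begin{lem}\label{L:family}
The gauge can be chosen so that $V(0)=u^m$, $V(R_sq)=R_sV(q)$, and $q\mapsto V(q)-u^m$ is a smooth map $\cM\to\Sch$.
\end{lem}

\begin{proof}
Fix a smooth function $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Start in the gauge where $\phi/|\phi|=p_q/|p_q|$. We claim that in this gauge the family is smooth in $(q,z)$, and that $1-|\phi|$ and $\alpha-d\arg p_q$ decay rapidly with all derivatives in $(q,z)$, locally uniformly in $q$. In case (N) this is clear.

In case (C), by \cite{T,JT}, $\phi=p_qe^{\sigma/2}$ and $\alpha=\frac12(\p_2\sigma,-\p_1\sigma)$, where $\sigma$ is the unique solution of
\begin{equation}\label{taubes}
\Delta\sigma=|p_q|^2e^\sigma-1,\qquad\sigma+\log|p_q|^2\to0\ \text{ as }|z|\to\infty .
\end{equation}
The convergence is exponential. Locally in $q$, fix $r$ larger than the moduli of the roots, and write $\sigma=-\zeta(|z|/r)\log|p_q|^2+\tilde\sigma$. For $|z|\ge2r$ the equation reads $\Delta\tilde\sigma=e^{\tilde\sigma}-1$. Hence \eqref{taubes} is a smooth equation for $(q,\tilde\sigma)$, with $\tilde\sigma\in\ip z^{-k}H^{k+2}$. Its linearization in $\tilde\sigma$ is $-\Delta+|\phi|^2$. The claim follows from Lemma \ref{L:weights}, the implicit function theorem and uniqueness.

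Now choose a smooth rotation-invariant function $r(q)>0$ such that $|p_q/z^m-1|<\frac12$ for $|z|\ge r(q)$. The gauge transformation with phase $-\zeta(|z|/r(q))\operatorname{Arg}(p_q/z^m)$ produces the required family.
\end{proof}

From now on a subscript $q$ refers to $V(q)$. Define
\begin{equation}\label{Z}
Z_q\dot q:=\big(1-G_q(G_q^*G_q)^{-1}G_q^*\big)\,dV(q)\dot q,\qquad\mathfrak g_q(\dot q,\dot q):=\|Z_q\dot q\|_{L^2}^2 .
\end{equation}

\begin{lem}\label{L:spectral}
$Z_q$ is an isomorphism of $T_q\cM$ onto $\ker L_q$. The orthogonal projection $\Pi_q$ onto $\ker L_q$ has a Schwartz integral kernel depending smoothly on $q$. Locally uniformly in $q$,
\begin{equation}\label{coercive}
(L_qw,w)\ge c\,\|(1-\Pi_q)w\|_{H^1}^2 .
\end{equation}
If $f\in\Sch$ satisfies $\Pi_qf=0$ and $G_q^*f=0$, then $v=(L_q+\Pi_q)^{-1}f$ lies in $\Sch$, depends smoothly on $(q,f)$, and solves $E''(V(q))v=f$, $G_q^*v=0$.
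\end{lem}

\begin{proof}
We use two known results. In case (N), $\ker L_q$ is spanned by $Y_1,Y_2$, and $L_q\ge c>0$ on their orthogonal complement. This is the stability theorem of \cite[Theorem 1 and Section 3]{GS}. In case (C), $L_q\ge0$ and $\dim\ker L_q=2m$; see \cite{St} and \cite[Section 6]{GS}. Since the essential spectrum is then $[1,\infty)$, there is again a gap above $0$.

Differentiating $E'(V(q))=0$ shows that $Z_q$ maps into $\ker L_q$. In case (N), $Z_q\dot q=-\dot q^jY_j$. In case (C), suppose that $Z_q\dot q=0$. Then the variation of $|\phi|^2=|p_q|^2e^\sigma$ vanishes, so $2\operatorname{Re}(\dot p/p_q)=-\dot\sigma$ is locally bounded. Hence $\dot p/p_q$ has no poles, and $\dot p=0$ because $\deg\dot p<m$. So $Z_q$ is an isomorphism in both cases.

The statement about $\Pi_q$ now follows from Lemmas \ref{L:weights} and \ref{L:family}. The gap and G\aa rding's inequality give \eqref{coercive}. Lemma \ref{L:weights} applies to $L_q+\Pi_q$ and gives $v\in\Sch$ with $L_qv=f$. Applying $G^*$ yields $G^*G(G^*v)=0$. Therefore $G^*v=0$ and $E''v=f$.
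\end{proof}

At a critical point, the variation of $e$ in the direction $w$ is $\p_j(Y_j\cdot w)$. So for any polynomial $\rho(z)$,
\begin{equation}\label{moment}
d_q\Big(\int\rho\,e(V(q))\,dz\Big)\dot q=-\big(\p_j\rho\,Y_j,\,dV\dot q\big)=-\big(\p_j\rho\,Y_j,\,Z_q\dot q\big),
\end{equation}
where the second equality comes from gauge invariance. In case (N) this becomes
\begin{equation}\label{momentN}
(\p_j\rho\,Y_j,Y_l)=\int\p_l\rho\ e\,dz .
\end{equation}
Taking $\rho$ linear, we find that in case (N) the metric $\mathfrak g$ is $E(u^m)$ times the Euclidean one. Also $M^{jk}(q)=M^{jk}(0)+E(u^m)q^jq^k$. Thus \eqref{reduced} is the Jacobi equation, as claimed earlier.

The next lemma is contained in \cite[Lemmas 2.5 and 2.6]{LO}. We include the short proof.

\begin{lem}\label{L:moments}
In case {\rm(C)}, let $z_1,\dots,z_m$ be the roots of $p_q$. Then
\begin{equation}\label{Mjk}
M^{jk}(q)=\pi\sum_{r=1}^mz_r^jz_r^k+\frac12\delta^{jk}\int\big(|\phi|^2-1-\log|\phi|^2\big)\,dz .
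\end{equation}
The function $I$ is proper, and $|dM^{jk}|_{\mathfrak g}+|\cR q|_{\mathfrak g}\le C\sqrt I$ on $\cM$.
\end{lem}

\begin{proof}
The first order vortex equations give $e=\frac14(1-|\phi|^2)+\frac14\Delta|\phi|^2$. By \eqref{taubes}, this equals $\pi\sum\delta_{z_r}+\frac14\Delta(|\phi|^2-1-\log|\phi|^2)$, which proves \eqref{Mjk}. The integrand in \eqref{Mjk} is nonnegative, so $I\ge\pi\sum|z_r|^2$. The last bound follows from \eqref{moment}, \eqref{Ru} and $|Y_j|^2\le2e$.
\end{proof}

\section{The abelian Higgs model in normal coordinates: approximate solutions}\label{S:approx}

\subsection{A frame and a time function}
The first lemma is applied before $T$ is decreased as in Section \ref{S:coords}.

\begin{lem}\label{L:frame}
There are an orthonormal normal frame with $\omega_0=0$ and a smooth map $\Theta:((-T,T)\times\R^n)\setminus\Gamma\to S^1$ such that $\Theta(\psi(y,\xi))=\xi/|\xi|$ near $\Gamma$ and $\Theta=1$ for large $|x|$.
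\end{lem}

\begin{proof}
Once oriented, the normal bundle $N\Gamma$ is a Hermitian line bundle. Let $\pi:\mathcal O\to\Gamma$ be a tubular neighborhood, with points $y+\nu$, $\nu\in N_y\Gamma$. Over $\mathcal O\setminus\Gamma$, the bundle $\pi^*N\Gamma$ has the unit section $\mathsf s=\nu/|\nu|$. Glue $\pi^*N\Gamma$ to the trivial bundle over the complement of $\Gamma$ by identifying $\mathsf s$ with $1$. The result is a line bundle over a contractible slab, so it has a unit section $\mathsf e$.

Let $\bar\nu_1$ equal $\mathsf e$ on $\Sigma$ and be parallel along $\p_0$, and let $\bar\nu_2=i\bar\nu_1$. The map $\pi^*\bar\nu_1/\mathsf e:\mathcal O\to S^1$ equals $1$ on the deformation retract $\Sigma$, so it has a real phase. Multiplying $\mathsf e$ by the exponential of a cutoff of this phase, we arrange that $\mathsf e=\pi^*\bar\nu_1$ near $\Gamma$. Set $\Theta=\mathsf s/\mathsf e$.

Finally, $\Gamma$ is bounded because $\p_0$ is timelike. The exterior of a ball in $\R^n$ is simply connected, so $\Theta$ has a real phase for large $|x|$, and we cut this phase off.
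\end{proof}

Let $X_a:=\p_a-\omega_a\p_\theta$. These vector fields have the same form in the variables $(y,\xi)$ and $(y,z)$, and $X_0=\p_0$. The frame $X_a,\p_{z^j}$ is dual to $dy^a,\vartheta^j$, and
\[
d\psi_\e(X_a)=(1-\e z^jK_j)\p_a\in T_y\Gamma,\qquad d\psi_\e(\p_{z^j})=\e\bar\nu_j .
\]
So the Minkowski metric and volume form become
\begin{equation}\label{metric}
g_{ab}(y,\e z)\,dy^ady^b+\e^2\vartheta^j\vartheta^j,\qquad \e^2J(y,\e z)\,dz\,d{\rm vol}_\gamma,
\end{equation}
where $g_{ab}(y,\xi)=\gamma\big((1-\xi^jK_j)\p_a,(1-\xi^kK_k)\p_b\big)$ and $J(y,\xi)=\det(1-\xi^jK_j)$. Since $\Gamma$ is minimal,
\begin{equation}\label{logJ}
-\log J=\tfrac12S_{jk}\xi^j\xi^k+\tfrac13\tr\big((\xi^jK_j)^3\big)+O(|\xi|^4).
\end{equation}

Fix $T_1\in(T_0,T)$. From now on we work in the slab $|t|<T_1$. Choose $r_0$ so small that the following hold for $|\xi|\le r_0$: the map $\psi$ is an embedding, $\Theta=\xi/|\xi|$, $J\ge\frac12$, $\p_0t>0$, $g^{00}<0$, the matrix $(g^{ab})_{a,b\ge1}$ is positive definite, and
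\begin{equation}\label{r0}
|t-y^0|<\min\{T-T_1,\tfrac12(T_1-T_0)\}.
\end{equation}

The coercivity \eqref{coercive} holds on normal planes. We therefore need spacelike slices that are unions of normal discs near $\Gamma$. Adapted coordinates play this role in \cite{dPJM}. A logarithmic cutoff provides such slices for any velocity.

\begin{lem}\label{L:tau}
There are $\delta\in(0,r_0/4)$ and a smooth function $\tau$ on $\{|t|<T_1\}$ such that $d\tau$ is uniformly timelike, $\p_t\tau>0$, $\tau=y^0$ in $\cN_{4\delta}$, $\tau=t$ outside $\cN_{r_0}$, and $\sup|\tau-t|<\frac12(T_1-T_0)$.
\end{lem}

\begin{proof}
For small $\kappa>0$, take a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ near $0$, is supported in $[0,\kappa]$, and satisfies $|r\chi'(r)|\le\kappa$. Such a function exists because $\int_0dr/r$ diverges. Put $\tau=t+\chi(|\xi|)(y^0-t)$. Since $y^0-t=O(|\xi|)$,
\[
d\tau=(1-\chi)\,dt+\chi\,dy^0|_{\xi=0}+O(\kappa).
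\]
The covector $dy^0|_{\xi=0}$ is the part of $dt$ tangential to $\Gamma$. It is timelike and lies in the same open convex cone as $dt$. So $d\tau$ stays in a compact subset of that cone if $\kappa$ is small. Now choose $\delta$ so that $\chi=1$ on $[0,4\delta]$.
\end{proof}

\subsection{The equations for the profile}
On pairs $u$ and their variations let $\nabla_a=\p_a+\omega_a\cR$. On real-valued quantities let $\nabla_a=X_a$. In both cases the Levi-Civita connection of $\gamma$ acts on tangential indices. For $w=(\eta,b)$ put $\nabla_a^\beta w:=\nabla_aw-(i\beta_a\eta,0)$. From \eqref{profile} and $[X_a,X_b]=-\Omega_{ab}\p_\theta$ we compute
\begin{align*}
P_a&:=\big(D_{X_a}\phi,\ \psi_\e^*\F(X_a,\p_{z^j})\,dz^j\big)=\nabla_au-G_u\beta_a,\\
F_{ab}&:=\psi_\e^*\F(X_a,X_b)=X_a\beta_b-X_b\beta_a+(\alpha\cdot z^\perp-m)\Omega_{ab}.
\end{align*}
We raise the indices of $F_{ab}$ with $g^{ab}$. By \eqref{metric}, the action of \eqref{lag} is
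\[
\iint\Big(e(u)+\frac{\e^2}2g^{ab}P_a\cdot P_b+\frac{\e^4}4F_{ab}F^{ab}\Big)J\,dz\,d{\rm vol}_\gamma .
\]
Its first variation is $\iint(\bN\cdot\dot u+\e^2\bT^a\dot\beta_a)J\,dz\,d{\rm vol}_\gamma$, where
\begin{align}
\bN&=E'(u)-(\p_{z^j}\log J)\,Y_j(u)-\frac{\e^2}J\nabla_a^\beta(Jg^{ab}P_b)+\frac{\e^4}2F^{ab}\Omega_{ab}\,(0,z^\perp),\label{N}\\
\bT^a&=-\frac1JG_u^*(Jg^{ab}P_b)-\frac{\e^2}J\nabla_b(JF^{ba}).\label{T}
\end{align}
Up to powers of $\e$, these are the components of $\cE(\cU)$ in our frame. The action is invariant under $\dot u=G_u\chi$, $\dot\beta_a=X_a\chi$. Hence every profile satisfies
\begin{equation}\label{noether}
G_u^*(J\bN)=\e^2\nabla_a(J\bT^a).
\end{equation}

To have \eqref{N}--\eqref{noether} for all $z\in\R^2$, we replace the argument $\xi$ of $J$ and $g^{ab}$ by $\chi(\xi)\xi$. Here $\chi$ is a cutoff that equals $1$ on $B_{4\delta}$ and is supported in $B_{r_0}$.

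\subsection{Solution to all orders}
We look for $u=V(q)+\e^2v$, with $q\in C^\infty(\Gamma;\cM)$ and $\beta,v\in C^\infty(\Gamma;\Sch)$. Then $E'(u)$, $Y_j(u)$, $P_a$ and $F_{ab}$ all lie in $C^\infty(\Gamma;\Sch)$. Because $E'(V(q))=0$ and \eqref{logJ} has no linear term,
\[
\Phi(\e;q,\beta,v):=(\e^{-2}\bN,\bT)\in C^\infty(\Gamma;\Sch)
\]
is smooth up to $\e=0$. Its value at $\e=0$ is
\begin{equation}\label{Phi0}
\bN_0=E''(V(q))v+S_{jk}z^kY_j-\nabla_a^\beta P^a,\qquad\bT_0^a=G_q^*G_q\big(\beta^a-\beta^a[q]\big).
\end{equation}
Here $Y_j$ and $P_a$ are evaluated at $u=V(q)$, indices are raised with $\gamma$, and
\[
\beta_a[q]:=(G_q^*G_q)^{-1}G_q^*\,dV(q)\nabla_aq .
\]
We have used the equivariance of $V$, which gives $\nabla_aV(q)=dV(q)\nabla_aq$. Let $Z_q^*$ be the adjoint of $Z_q$ with respect to $\mathfrak g$.

\begin{lem}\label{L:project}
If $\beta=\beta[q]$, then for every $v$,
\[
G_q^*\bN_0=0,\qquad Z_q^*\bN_0=-\big(\nabla^a\nabla_aq+\grad_{\mathfrak g}W\big).
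\]
\end{lem}

\begin{proof}
The first identity is the leading order of \eqref{noether}. For the second, consider $\int_\Gamma\big(\frac12(P^a,P_a)-W\big)$ as a functional of $(q,\beta)$. It is stationary in $\beta$ at $\beta[q]$. There $P_a=Z_q\nabla_aq$, so its value is \eqref{redaction}. Using \eqref{moment} and $E''\,dV=0$, the variation of \eqref{redaction} in a compactly supported direction $\dot q$ is therefore $\int_\Gamma(\bN_0,dV\dot q)$. By the first identity this equals $\int_\Gamma(\bN_0,Z_q\dot q)$.
\end{proof}

\begin{prop}\label{P:formal}
Let $q_0$ solve \eqref{reduced}. There is a family $(q_\e,\beta_\e,v_\e)$, smooth in $\e\in[0,1]$ and with $q_\e=q_0$ at $\e=0$, such that $\Phi(\e;q_\e,\beta_\e,v_\e)=O(\e^\infty)$ in $C^\infty(\Gamma;\Sch)$.
\end{prop}

\begin{proof}
We determine the Taylor coefficients $(q_k,\beta_k,v_k)$ one at a time.

{\bf 1.} Take $\beta_0=\beta[q_0]$, so that $\bT_0=0$. By Lemmas \ref{L:project} and \ref{L:spectral}, we can then choose $v_0$ so that $\bN_0=0$.

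{\bf 2.} Let $k\ge1$, and suppose that the terms of order less than $k$ give
\[
\Phi=\e^k(\mathbf n_k,\mathbf t_k)+O(\e^{k+1}).
\]
Adding $\e^k(q_k,\beta_k,v_k)$ changes the coefficient of $\e^k$ by the derivative of \eqref{Phi0} at $(q_0,\beta_0,v_0)$ in that direction. Write
\[
\beta_k=\tfrac d{ds}\big|_{s=0}\,\beta[q_0+sq_k]+\tilde\beta .
\]
The second component of the new coefficient is $\mathbf t_k+G^*G\tilde\beta$. We choose $\tilde\beta$ to make it vanish. The first component is then $\mathbf n+E''v_k$, where
\[
\mathbf n=\mathbf n_k+(\p_\beta\bN_0)\tilde\beta+\tfrac d{ds}\big|_{s=0}\,\bN_0\big(q_0+sq_k,\beta[q_0+sq_k],v_0\big).
\]

Let $\cJ$ be the linearization at $q_0$ of the left side of \eqref{reduced}. Since $\bN_0=0$ at $s=0$, Lemma \ref{L:project} shows that $Z^*\mathbf n=0$ if and only if
\begin{equation}\label{qk}
\cJ q_k=Z^*\big(\mathbf n_k+(\p_\beta\bN_0)\tilde\beta\big).
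\end{equation}
This is a linear system with smooth coefficients and principal part $\gamma^{ab}\p_a\p_b$, and the slices of $\Gamma$ are compact and spacelike. We let $q_k$ be its solution on $\Gamma$ with zero Cauchy data.

We now have $\bT=O(\e^{k+1})$ and $\e^{-2}\bN=O(\e^k)$. So \eqref{noether} gives $G^*\mathbf n=0$. By Lemma \ref{L:spectral}, $v_k=-(L+\Pi)^{-1}\mathbf n$ solves $\mathbf n+E''v_k=0$. This completes the induction.

{\bf 3.} Borel's lemma, which holds in Fr\'echet spaces, gives a smooth family with these Taylor coefficients. Along this family $\Phi$ is smooth in $\e$ and has zero Taylor series.
\end{proof}

Let $\cU^{\rm in}$ be the configuration with profile $(V(q_\e)+\e^2v_\e,\beta_\e)$. The vacuum $\cU^{\rm vac}:=(\Theta^m,m\ip{i\Theta,d\Theta})$ is an exact solution off $\Gamma$, with profile $((e^{im\theta},m\,d\theta),0)$. The two differ by $O(\e^\infty)$, with all derivatives, where $\delta/2\le|\xi|\le4\delta$. Take a cutoff $\chi(|\xi|)$ equal to $1$ in $\cN_{\delta/2}$ and to $0$ outside $\cN_\delta$, and set
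\[
\cU^{\rm ap}:=\chi\,\cU^{\rm in}+(1-\chi)\,\cU^{\rm vac}.
\]
Then $\cE(\cU^{\rm ap})$ vanishes outside $\cN_\delta$, and for all $k$,
\begin{equation}\label{apbounds}
|\p^k\cE(\cU^{\rm ap})|=O(\e^\infty),\qquad|\p^k\vp^{\rm ap}|+\e|\p^k\A^{\rm ap}|\le C_k\e^{-k}.
\end{equation}

\section{Energy estimates for the linearized equation}\label{S:energy}

For $w=(\eta,B)$, with $B$ a $1$-form on spacetime, we write $\cU+w:=(\vp+\eta,\A+\e^{-1}B)$ and
\[
\cG_{\cU}\chi:=(i\e^{-1}\chi\vp,\,d\chi),\qquad\cG_{\cU}^*w:=\e^{-1}\ip{i\vp,\eta}-\p^\mu B_\mu .
\]
For every configuration,
\begin{equation}\label{noether2}
\cG_\cU^*\cE(\cU)=0,\qquad\cG_\cU^*\cG_\cU=-\Box+\e^{-2}|\vp|^2 .
\end{equation}
In the rest of this section $\cU=\cU^{\rm ap}$. We study $\cP:=\cE'(\cU)+\cG_\cU\cG_\cU^*$, which is given by
\begin{equation}\label{P}
\cP w=\begin{pmatrix}-D^\nu D_\nu\eta+\e^{-2}\Lambda_\vp\eta+2i\e^{-1}B^\nu D_\nu\vp\\[2pt]-\Box B_\mu+\e^{-2}|\vp|^2B_\mu+2\e^{-1}\ip{iD_\mu\vp,\eta}\end{pmatrix}.
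\end{equation}
A direct energy estimate for $\cP$ would lose a factor exponential in $1/\e$. The main result of this section is that there is no such loss.

\begin{prop}\label{P:L2}
Let $f\in C_c^\infty((0,T_0)\times\R^n)$, and let $w$ solve $\cP w=f$ with $w=0$ for $t\le0$. Then, with norms taken over $(0,T_0)\times\R^n$ and $C$ independent of $\e$,
\[
\|w\|_{L^2}+\e\|\p w\|_{L^2}\le C\|f\|_{L^2}.
\]
\end{prop}

\subsection{The operator near $\Gamma$}
Suppose first that $w$ is smooth and vanishes outside $\cN_{3\delta}$. At the point $\psi_\e(y,z)$, identify $B$ with a vector and split it as $B=b_j\bar\nu_j(y)+B^\top$, with $B^\top\in T_y\Gamma$. We keep $B^\top$ in Cartesian components and set
\[
\bw:=(\eta,b_1,b_2,B^\top)=\Xi(y)\,w\ \in\ \C\times\R^2\times\R^{1+n}.
\]
The target carries the \emph{Euclidean} inner product. The matrix $\Xi$ depends only on $y$ and has a smooth left inverse.

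For each $y$, let $\phi_q$ be the Higgs field of $V(q)$, $q=q_\e(y)$, and define on $L^2(\R^2)$
\[
\bL:=L_{q}\oplus(-\Delta+|\phi_q|^2),\qquad\Pi:=\Pi_{q}\oplus0,\qquad\bw^\perp:=(1-\Pi)\bw .
\]
Thus $B^\top$ is part of $\bw^\perp$, and \eqref{coercive} holds for $\bL$ and $\Pi$.

Fix a volume form $d\sigma$ on $\Sigma$. Until the end of Section \ref{S:inner}, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\Sigma\times\R^2,d\sigma\,dz)$ at fixed $y^0$, and $\dv$ is the divergence with respect to $dy^0d\sigma\,dz$. We write $X\bw$ for the collection of all $X_a\bw$, measured with a fixed Riemannian metric on $\Gamma$. Set
\[
[\bw]^2:=\|X\bw\|^2+\|\bw\|^2+\e^{-2}\big(\|\bw^\perp\|^2+\|\p_z\bw^\perp\|^2\big).
\]
On the support of $\bw$ we have $\ip z\le C/\e$, and $\Pi$ has a Schwartz kernel. Writing $\bw=\Pi\bw+\bw^\perp$ on this support, we obtain
\begin{equation}\label{key}
\|\ip z\bw\|+\|\ip z\p_z\bw\|\le C[\bw].
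\end{equation}

\begin{lem}\label{L:structure}
We have
\begin{equation}\label{structure}
\Xi\,\cP w=-\dv\big(g^{ab}(X_b\bw)X_a\big)+\e^{-2}\bL\bw+\e^{-1}(0,0,0,\mathsf c\,\eta)+\mathbf r,
\end{equation}
where $\|\mathbf r\|\le C[\bw]$, and $\mathsf c(y,z):\C\to\R^{1+n}$ is real-linear with $|\mathsf c|+|\p_0\mathsf c|\le C$.
\end{lem}

\begin{proof}
By \eqref{key}, it is enough to show that
\begin{equation}\label{rbound}
|\mathbf r|\le C\big(|X\bw|+\ip z(|\bw|+|\p_z\bw|)+\e^{-1}|B^\top|\big).
\end{equation}
The fields $X_a$, applied to smooth functions of $(y,\e z)$, give functions that are bounded uniformly in $\e$. By \eqref{logJ}, $\e^{-2}|\p_z\log J|\le C|z|$. So \eqref{metric} gives, for scalar $f$,
\[
\Box f=\dv\big(g^{ab}(X_bf)X_a\big)+\e^{-2}\Delta_zf+O\big(|Xf|+|z||\p_zf|\big).
\]
The same formula holds for $D^\nu D_\nu\eta$, with $D_jD_j$ in place of $\Delta_z$ and a further error $O(\ip z|\eta|)$. This is because $\A(X_a)=\beta_a-m\omega_a$ and its $X$-derivatives are bounded.

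Since $\Xi$ is independent of $z$ and the metric \eqref{metric} has no mixed terms,
\[
\Box(\Xi w)-\Xi\,\Box w=2g^{ab}(\p_a\Xi)X_bw+(\Box\Xi)w=O(|X\bw|+|\bw|).
\]

Next, $D\vp=\e^{-1}(D_j\phi)\bar\nu_j+(D\vp)^\top$, where $(D\vp)^\top=g^{ab}(D_{X_a}\phi)\,d\psi_\e(X_b)$ is bounded together with its $\p_0$-derivative. In \eqref{P}, the normal part of $D\vp$ produces $\e^{-2}$ times the coupling terms of \eqref{L}. The tangential part contributes $O(\e^{-1}|B^\top|)$ to the first row. In the equation for $B^\top$ it contributes $\e^{-1}\mathsf c\,\eta$, with $\mathsf c\,\eta:=2\ip{i(D\vp)^\top,\eta}$.

The terms of order $\e^{-2}$ thus form the operator $L_u\oplus(-\Delta+|\phi|^2)$, where $u$ comes from the profile of $\cU^{\rm ap}$. Since $u-V(q_\e)=O(\e^2)$ in $C^1$, replacing this operator by $\bL$ adds $O(|\bw|+|\p_z\bw|)$ to $\mathbf r$. This proves \eqref{rbound}.
\end{proof}

\subsection{A differential energy inequality}\label{S:inner}

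\begin{lem}\label{L:inner}
There is a functional $\mathbf E(y^0)$, quadratic in $\bw$, with
\[
C^{-1}[\bw]^2\le\mathbf E\le C[\bw]^2,\qquad\mathbf E'\le C\big(\mathbf E+\|\cP w\|^2\big).
\]
\end{lem}

\begin{proof}
We pair \eqref{structure} with
\[
\mathbf m:=\p_0\bw-\dot\Pi\bw,\qquad\dot\Pi:=\p_0\Pi .
\]
The second term compensates for the motion of $\ker\bL$, as in Kato's adiabatic theory \cite{K}. The operator $\dot\Pi$ has a Schwartz kernel that is smooth in $y$. So it is bounded, and so are its commutators with the $X_a$. Hence
\begin{equation}\label{mbound}
\|\dot\Pi\bw\|\le C\|\bw\|,\qquad\|X(\dot\Pi\bw)\|+\|\mathbf m\|\le C[\bw].
\end{equation}
Below, $\equiv$ means equality up to $O([\bw]^2)$.

{\bf 1.} Integrating by parts,
\[
\big(-\dv(g^{ab}(X_b\bw)X_a),\mathbf m\big)=-\frac d{dy^0}(g^{0b}X_b\bw,\mathbf m)+(g^{ab}X_b\bw,X_a\mathbf m).
\]
We have $X_a\p_0\bw=\p_0X_a\bw+(\p_0\omega_a)\p_\theta\bw$, and $\|\p_\theta\bw\|\le C[\bw]$ by \eqref{key}. Together with \eqref{mbound}, this shows that the last term is $\equiv\frac12\frac d{dy^0}(g^{ab}X_a\bw,X_b\bw)$. So the whole expression is
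\[
\equiv\frac d{dy^0}\Big(\mathbf K+(g^{0b}X_b\bw,\dot\Pi\bw)\Big),
\]
where
\[
\mathbf K:=\frac12(-g^{00}\p_0\bw,\p_0\bw)+\frac12\sum_{a,b\ge1}(g^{ab}X_a\bw,X_b\bw).
\]
By the choice of $r_0$, $\mathbf K$ is comparable to $\|X\bw\|^2$.

{\bf 2.} Note that $\mathbf m=\p_0(\bw^\perp)+\Pi\p_0\bw$, and that $\bL\bw=\bL\bw^\perp$ is orthogonal to the range of $\Pi$. Therefore
\[
\e^{-2}(\bL\bw,\mathbf m)=\frac1{2\e^2}\frac d{dy^0}(\bL\bw^\perp,\bw^\perp)-\frac1{2\e^2}\big((\p_0\bL)\bw^\perp,\bw^\perp\big).
\]
The last term is $O([\bw]^2)$, since $\p_0\bL$ is a first order operator in $z$ with bounded coefficients.

{\bf 3.} The last component of $\mathbf m$ is $\p_0B^\top$. Since $\e^{-1}\|B^\top\|\le[\bw]$ and $\|\p_0(\mathsf c\,\eta)\|\le C[\bw]$,
\[
\e^{-1}(\mathsf c\,\eta,\p_0B^\top)\equiv\frac d{dy^0}\,\e^{-1}(\mathsf c\,\eta,B^\top).
\]

{\bf 4.} Define
\[
\mathbf E:=\mathbf K+\frac1{2\e^2}(\bL\bw^\perp,\bw^\perp)+(g^{0b}X_b\bw,\dot\Pi\bw)+\frac1\e(\mathsf c\,\eta,B^\top)+C_*\|\bw\|^2 .
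\]
The third and fourth terms are bounded by $C\|\bw\|\,[\bw]$. By \eqref{coercive}, $\mathbf E$ is therefore comparable to $[\bw]^2$ once $C_*$ is large, independently of $\e$. Also $(\mathbf r,\mathbf m)\equiv0$ and $\frac d{dy^0}\|\bw\|^2\equiv0$. Steps 1--3 now give $\mathbf E'\equiv(\Xi\,\cP w,\mathbf m)$, and the lemma follows from \eqref{mbound}.
\end{proof}

\subsection{Proof of Proposition \ref{P:L2}}
The solution $w$ is smooth and spatially compactly supported on $|t|<T_1$. Let $T'=\frac12(T_0+T_1)$. By Lemma \ref{L:tau}, the sets $H_s=\{\tau=s\}$, $|s|\le T'$, are uniformly spacelike graphs over $\R^n$. They cover $[0,T_0]\times\R^n$, and $w$ vanishes near $H_{-T'}$.

Let $\zeta(|\xi|)$ be a cutoff equal to $1$ in $\cN_{2\delta}$ and to $0$ outside $\cN_{3\delta}$. Put $w^{\rm in}=\zeta w$ and $w^{\rm out}=(1-\zeta)w$. Let $\bw$ correspond to $w^{\rm in}$, and set
\[
\mathsf H(s):=\e^2[\bw]^2\big|_{y^0=s}+\int_{H_s}\big(|\p w^{\rm out}|^2+\e^{-2}|w^{\rm out}|^2\big).
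\]
In $\cN_{4\delta}$ the slice $H_s$ is $\{y^0=s\}$, and its surface measure is comparable to $\e^2d\sigma\,dz$. Moreover
\[
|\p w^{\rm in}|\le C\big(|X\bw|+|\bw|+\e^{-1}|\p_z\bw|\big),
\]
and $\e^{-1}\le C|z|$ outside $\cN_{2\delta}$. So \eqref{key} gives
\begin{equation}\label{Hcontrols}
\int_{H_s}\big(|w|^2+\e^2|\p w|^2\big)+\int_{H_s\setminus\cN_{2\delta}}|\p w|^2\le C\,\mathsf H(s).
\end{equation}
The commutator $[\cP,\zeta]w$ is supported outside $\cN_{2\delta}$, where $\A$ is bounded. It is therefore $O(|\p w|+|w|)$, and
\begin{equation}\label{sources}
\int_{H_s}\big(|\cP w^{\rm in}|^2+|\cP w^{\rm out}|^2\big)\le C\,\mathsf H(s)+C\int_{H_s}|f|^2 .
\end{equation}

On the support of $w^{\rm out}$ we have $\cU=\cU^{\rm vac}$. In terms of $\operatorname{Re}(\bar\vp\eta)$, $\operatorname{Im}(\bar\vp\eta)$ and $B_\mu$, the operator $\cP$ is diagonal there. Its entries are $-\Box+\lambda\e^{-2}$ and $-\Box+\e^{-2}$. The flux through $H_s$ of the usual Klein-Gordon energy is comparable to the second term of $\mathsf H(s)$.

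We add the Klein-Gordon energy inequality for $w^{\rm out}$ to $\e^2$ times the integrated inequality of Lemma \ref{L:inner}. Using \eqref{sources}, we get
\[
\mathsf H(s)\le C\int_{-T'}^s\mathsf H(s')\,ds'+C\|f\|_{L^2}^2 .
\]
Gronwall's inequality and \eqref{Hcontrols} complete the proof.\qed

\subsection{Higher derivatives}
Let $\|w(t)\|_s:=\|w(t)\|_{H^{s+1}(\R^n)}+\|\p_tw(t)\|_{H^s(\R^n)}$.

\begin{prop}\label{P:Hs}
For each integer $s\ge0$ there are $k_s$ and $C_s$, independent of $\e$, such that for $0\le t\le T_0$ and all $w\in C([0,t];H^{s+1})\cap C^1([0,t];H^s)$,
\[
\|w(t)\|_s\le C_s\,\e^{-k_s}\big(\|w(0)\|_s+\|\cP w\|_{L^2(0,t;H^s)}\big).
\]
\end{prop}

\begin{proof}
By \eqref{apbounds}, $\cP=-\Box+\e^{-1}\mathsf a^\mu\p_\mu+\e^{-2}\mathsf b$, where the derivatives of order $k$ of $\mathsf a$ and $\mathsf b$ are $O(\e^{-k})$. For fixed $\e$ the Cauchy problem for $\cP$ is well posed. So Proposition \ref{P:L2} extends by density to all $f\in L^2$. It also holds on shorter time intervals, since we may extend $f$ by zero.

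If $w$ has zero data, it follows that $\|\Box w\|_{L^2}\le C\e^{-2}\|\cP w\|_{L^2}$. The energy inequality for $\Box$ then gives the case $s=0$. For general data we first subtract the free wave with the same data. This gives the case $s=0$ with $k_0=4$.

If $\p_x^\kappa$ is a spatial derivative of order $s\ge1$, then
\[
\|[\cP,\p_x^\kappa]w(t)\|_{L^2}\le C\e^{-s-2}\|w(t)\|_{s-1}.
\]
So the general case follows by induction, applying the case $s=0$ to $\p_x^\kappa w$.
\end{proof}

The same estimates hold for negative times, by reversing $t$.

\section{Proofs of the main theorems}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\cU=\cU^{\rm ap}$ be built from $q_0=q$. We look for a solution $\cU+w$ in the gauge $\cG_\cU^*w=0$. This is a perturbative Lorenz gauge, as in \cite{GJ}.

{\bf 1.} Consider the system
\begin{equation}\label{gaugefixed}
\cE(\cU+w)+\cG_{\cU+w}\chi=0,\qquad\chi:=\cG_\cU^*w .
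\end{equation}
It has the form $\cP w=-\cE(\cU)-\mathcal Q(w)$, where $\mathcal Q$ is a sum of quadratic and cubic terms in $(w,\p w)$. For an integer $s>n/2$ the space $H^s$ is an algebra, so by \eqref{apbounds},
\[
\|\mathcal Q(w)\|_{H^s}\le C\e^{-s-2}\|w\|_s^2\qquad\text{if }\|w\|_s\le1 .
\]
Thus \eqref{gaugefixed} is a semilinear wave system. Its solution exists, is unique, and keeps the regularity of its data for as long as $\|w\|_s$ stays bounded.

Let $\mathsf X(t)=\sup_{0\le t'\le t}\|w(t')\|_s$. While $\mathsf X\le1$, Proposition \ref{P:Hs} gives
\[
\mathsf X(t)\le C\e^{-k_s}\big(\|w(0)\|_s+O(\e^\infty)+\e^{-s-2}\mathsf X(t)^2\big).
\]
A continuity argument now shows that, for $N\ge k_s+s+3$ and small $\e$,
\begin{equation}\label{bootstrap}
\|w(0)\|_s\le\e^{N+k_s+1}\quad\Longrightarrow\quad w\text{ exists and }\|w(t)\|_s\le\e^N\text{ for }|t|\le T_0 .
\end{equation}

{\bf 2.} Suppose that the data satisfy $\chi=0$ and $\cE_0(\cU+w)=0$ at $t=0$. The component $\mu=0$ of \eqref{gaugefixed} then gives $\p_t\chi=0$ at $t=0$. Applying $\cG_{\cU+w}^*$ to \eqref{gaugefixed} and using \eqref{noether2}, we find
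\[
(-\Box+\e^{-2}|\vp+\eta|^2)\chi=0 .
\]
Hence $\chi=0$ for all times, and $\cE(\cU+w)=0$.

{\bf 3.} We choose data with $\p_tw=0$ and with $B_0$ the only nonzero component of $w$. Then $\chi=0$ at $t=0$, and the Gauss constraint becomes the linear equation
\[
(-\Delta+\e^{-2}|\vp|^2)B_0=-\cE_0(\cU)\qquad\text{on }\R^n .
\]
Since $|\vp|=1$ outside a fixed ball, Poincar\'e's inequality bounds this operator below by a positive constant independent of $\e\le1$. By \eqref{apbounds} and elliptic regularity, $B_0=O(\e^\infty)$ in every $H^s$.

Steps 1 and 2 give a smooth solution $\cU_\e=\cU+w$ for $|t|\le T_0$. By uniqueness, \eqref{bootstrap} applies to the same $w$ for every $s$ and $N$. So $w=O(\e^\infty)$ in every norm $\|\cdot\|_s$. By Sobolev embedding, and by \eqref{gaugefixed} for the higher time derivatives, $w=O(\e^\infty)$ in every $C^l$.

{\bf 4.} Part (a) follows from the Taylor expansion of $V(q_\e)+\e^2v_\e$ and $\beta_\e$.

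For (b), note that $e_\e(\cU^{\rm ap})$ vanishes outside $\cN_\delta$ and is at most $C_N\e^{-2}\ip z^{-N}$ inside. Since $\p_0t>0$, we can use $\xi$ and the coordinates of $\Sigma$ as coordinates on each time slice of $\cN_\delta$. This gives (b) for $\cU^{\rm ap}$, and $w$ contributes $O(\e^\infty)$.

For (c), write the given data as those of $\cU+w'$. Redefine $\p_tB_0'$ so that $\chi=0$ at $t=0$. This is a gauge transformation with phase $t^2f(x)$. It preserves the Gauss constraint, and it multiplies $\|w'(0)\|_s$ by at most $C\e^{-s-1}$. Now apply \eqref{bootstrap} and Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We follow the first steps of Proposition \ref{P:formal} with $q_0=0$.

{\bf 1.} Here $\beta_0=0$ and $v_0=-(L+\Pi)^{-1}(S_{jk}z^kY_j)$. Call a field \emph{even} if it is fixed by $R_\pi$. Since $R_\pi Y_j=-Y_j$, even fields are orthogonal to $Y_1,Y_2$, and $v_0$ is even.

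Because $\nabla_au^m=0$, we have $(\p_\beta\bN_0)\tilde\beta=G(\nabla_a\tilde\beta^a)$, which is also orthogonal to $Y_1,Y_2$. So \eqref{qk} reduces to
\begin{equation}\label{qkN}
E(u^m)\,(\nabla^a\nabla_aq_k+Sq_k)^l=-(\mathbf n_k,Y_l).
\end{equation}
For $u=u^m+\e^2v_0$ and $\beta=0$ we have $P_a=\e^2\nabla_av_0$. From \eqref{logJ}, \eqref{N} and \eqref{T} we read off
\[
\mathbf t_1=0,\qquad\mathbf n_1=\p_j\rho\,Y_j,\qquad\rho=\tfrac13\tr\big((z^jK_j)^3\big).
\]
By \eqref{momentN}, $(\mathbf n_1,Y_l)=\frac12I(0)\tr(K_lK_kK_k)$. Thus for $m=1$, $q_1$ is the solution $h$ of \eqref{correction}.

{\bf 2.} Let $n=3$. Then $z^jK_j$ is a traceless $2\times2$ matrix, so $\rho=0$ and $J=1-\frac12\e^2S_{jk}z^jz^k$. Hence $(q_1,\beta_1,v_1)=0$.

It follows that $\mathbf n_2$ is the coefficient of $\e^4$ in \eqref{N}, evaluated at $u=u^m+\e^2v_0$, $\beta=0$. In this coefficient $g^{ab}$ enters only through its value $\gamma^{ab}$ at $\e=0$. Since $u$ is even and $J(y,-\xi)=J(y,\xi)$, the field $\mathbf n_2$ is even. By \eqref{qkN}, $q_2=0$. Therefore
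\begin{equation}\label{n3}
V(q_\e)+\e^2v_\e=u^m+\e^2v_0+O(\e^3),\qquad\beta_\e=O(\e^2)
\end{equation}
in $C^\infty(\Gamma;\Sch)$. This gives \eqref{pointwise} for $n=3$. For $n\ge4$, \eqref{pointwise} follows from $q_\e=O(\e)$.

{\bf 3.} Let $m=1$. We construct $\cU_\e$ on a slightly longer time interval and take $r_0$ small, so that it is defined on every normal disc that meets $\{|t|\le T_0\}$. Outside $\cN_\delta$, $|\vp_\e|=1+O(\e^\infty)$. Inside, $\phi$ converges in every $C^l$ to $f_1(r)e^{i\theta}$. This function has a single nondegenerate zero, and its modulus is bounded below away from that zero.

By the implicit function theorem, $\phi(y,\cdot)$ has a single zero $z_\e(y)$, which is smooth in $y$. We have $h_\e=\e z_\e$. Since $\phi(y,\e q_1(y))=O(\e^2)$ in every $C^l$, we get $z_\e=\e q_1+O(\e^2)$.

For $m=1$, the Higgs component of an even field is an odd function of $z$, so it vanishes at $z=0$. When $n=3$, \eqref{n3} therefore gives $\phi(y,0)=O(\e^3)$ in every $C^l$. Thus $z_\e=O(\e^3)$ and $h_\e=O(\e^4)$.
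\end{proof}

\begin{rem}\label{R:sharp}
For $n=3$ and $m=1$, the same argument gives $h_\e=\e^4q_3+O(\e^5)$. Consider the collapsing circle of radius $\cos t$. Here $\omega=0$, $K_2=0$, $K_1=\cos^{-2}t\,\operatorname{diag}(1,-1)$ and $S_{11}=2\cos^{-4}t$. Since $G^*v_0=0$, we have $\mathbf t_2=0$ and $\beta_2=0$. The only contribution to $\mathbf n_3$ then comes from $g^{ab}=\gamma^{ab}+2\e z^1K_1^{ab}+O(\e^2)$, and
\[
(\mathbf n_3,Y_1)=2\big(z^1Y_1,(L+\Pi)^{-1}z^1Y_1\big)\,\nabla_a\big(K_1^{ab}\p_bS_{11}\big).
\]
The inner product is positive, and the last factor equals $-8$ at $t=0$. By \eqref{qkN}, $q_3$ is not identically zero.
\end{rem}

\begin{proof}[Proof of Theorem \ref{T3}]
{\bf 1.} A smooth solution of the semilinear system \eqref{reduced} can be continued for as long as $q$ stays in a compact set and $\p q$ stays bounded. Let $\ell_\pm$ be the null vector fields on $\Gamma$ with $\ell_\pm t=1$, and put $Q_\pm=\nabla_{\ell_\pm}q$.

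Equation \eqref{reduced} expresses the sum of $\nabla^2q(\ell_+,\ell_-)$ and $\nabla^2q(\ell_-,\ell_+)$ as a bounded multiple of $\grad W$. Their difference is $\Omega(\ell_+,\ell_-)\cR q$. By Lemma \ref{L:moments},
\[
|\nabla_{\ell_\mp}Q_\pm|_{\mathfrak g}\le C\big(|Q_+|_{\mathfrak g}+|Q_-|_{\mathfrak g}+\sqrt{I(q)}\big).
\]
Since $I$ is invariant under rotations, the same lemma gives $|\ell_+\sqrt{I(q)}|\le C|Q_+|_{\mathfrak g}$.

We integrate these inequalities along null curves. Gronwall's inequality then bounds the supremum of $|Q_+|_{\mathfrak g}+|Q_-|_{\mathfrak g}+\sqrt{I(q)}$ over each time slice. As $I$ is proper, the solution exists on all of $\Gamma$.

{\bf 2.} Let $\varsigma=\frac12(S_{11}-S_{22})+iS_{12}$. The squares of the roots of $p_q$ sum to $c_1^2-2c_2$, so \eqref{Mjk} gives
\[
W=\frac14(\tr S)\,I(q)+\frac\pi2\operatorname{Re}\big(\bar\varsigma\,(c_1^2-2c_2)\big).
\]
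The rotations $c_k\mapsto e^{iks}c_k$ fix no nonzero covector at $q=0$, so $dI(0)=0$. Hence $\grad W(y,0)=0$ if and only if $\varsigma(y)=0$. This is the second assertion.

{\bf 3.} Suppose that $\Gamma$ starts from rest, and let $\mathsf k$ be the curvature vector of $\Sigma$. At $t=0$ the mixed components of $K_j$ vanish, because $\p_0$ is constant along $\Sigma$. Minimality then gives $S=2\,\mathsf k\otimes\mathsf k$. A closed curve has $\mathsf k\ne0$ somewhere, and there $\varsigma\ne0$. By Step 2, the solution with zero data is not identically zero on any interval $0<y^0<t$.

Equation \eqref{reduced} is invariant under $R_\pi$. By uniqueness, this solution satisfies $R_\pi q=q$, and so $c_1=0$. A monic polynomial with $c_1=0$, other than $z^m$, has at least two distinct roots.
\end{proof}

\end{document}
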